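# Fast Finite-Sum Minimization Without Smoothness, at the Time and Memory Cost of SVRG

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that SVRG can be modified to work on arbitrary Lipschitz convex components. The new method, Kinetic SVRG, uses subgradients, takes $O(d)$ operations per evaluation in dimension $d$, and stores $O(1)$ vectors. It minimizes an average of $n$ convex 1-Lipschitz functions on the unit ball to accuracy $\epsilon$ with $\tilde O(n+\sqrt d/\epsilon)$ evaluations, against $O(1/\epsilon^2)$ for stochastic subgradient descent. More generally, the complexity bound of Hannah, Liu, O'Connor and Yin for SVRG, including its logarithmic speedup, holds for nonsmooth $\mu$-strongly convex sums once $\tilde O(G\sqrt{d/(\mu\epsilon)})$ is added to the condition number. Here $G$ bounds the jumps of the component subgradients. For $d=n^\beta$ and $\epsilon=n^{-\alpha}$, the method runs in time $O(nd)$ whenever $\alpha<1-\beta/2$. A lower bound shows that no algorithm has linear cost beyond this threshold. The method is a stochastic heavy ball that randomly rejects some of its updates. A time-reversal argument shows that the noise it accumulates is governed by the dimension rather than by the number of steps.

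## 1 Introduction

We study the minimization of
$$F(x)=\frac1n\sum_{i=1}^n f_i(x),\qquad x\in\mathbb R^d,\tag{1.1}$$
where each $f_i$ is convex and is accessed through a first-order oracle. Suppose that the $f_i$ are $L$-smooth, that $F$ is $\mu$-strongly convex, and let $\kappa=L/\mu$. Then variance reduction methods such as SVRG (Johnson and Zhang 2013), SAGA (Defazio et al. 2014) and SARAH (Nguyen et al. 2017) need $O((n+\kappa)\ln(1/\epsilon))$ component gradients. Hannah et al. (2018) improved the bound for SVRG to
$$O\Big((n+\kappa)\Big(1+\frac{\ln(1/\epsilon)}{1+(\ln(n/\kappa))_+}\Big)\Big).\tag{1.2}$$
So if $\kappa\le n^{1-\Omega(1)}$, a constant number of passes gives any inverse polynomial accuracy. Each step costs $O(d)$ operations, and only a few vectors are stored.

These results rely on $\nabla f_i(x)-\nabla f_i(y)$ being small when $x$ and $y$ are nearly optimal. That fails for hinge and quantile losses, for structured prediction losses, and for recourse functions in stochastic programming. For general $M$-Lipschitz components on a ball of radius $R$, the main published options are the following.

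* Stochastic subgradient descent (SGD) has cheap steps, but takes $O(M^2R^2/\epsilon^2)$ of them.
* Cutting plane methods take $\tilde O(d)$ full passes and store $d\times d$ matrices (Jiang et al. 2020).
* With the proximal map of every $f_i$, one can smooth the components, and $\tilde O(n+\sqrt nMR/\epsilon)$ proximal calls suffice (Woodworth and Srebro 2016; Allen-Zhu 2017). Song et al. (2021) treat linear predictors in this model. For a general component, however, one proximal call is itself a convex program.
* Randomized smoothing (Duchi et al. 2012) has been combined with SVRG by Huang (2018). The gradients of the smoothed components must then be estimated by sampling, which adds its own noise.

In unrestricted dimension, subgradient methods cannot improve on SGD, even for $n=1$. But in the big data regime $d$ is often much smaller than $n$. We know of no published method for general Lipschitz components that uses this to beat SGD while keeping its cost per step.

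In Section 2 we give such a method. It keeps the structure of SVRG: one snapshot, one full subgradient per epoch, and two evaluations of a random component per step. It satisfies (1.2) with $\kappa$ replaced by an effective condition number that accounts for nonsmoothness. In Section 2.1 we show that the accuracy it reaches in nearly linear time is optimal up to logarithms. Together these give the following corollary.

**Corollary 1.** *Let the $f_i$ be convex and $M$-Lipschitz on a ball of radius $R$. Let $d=\lfloor n^\beta\rfloor$ and $\epsilon=MRn^{-\alpha}$, for fixed $\beta\in(0,1]$ and $\alpha>0$.*

* *If $\alpha<1-\beta/2$, Kinetic SVRG reaches expected suboptimality $\epsilon$ with $O(n)$ oracle calls and $O(nd)$ operations in expectation, using $O(d)$ memory.*
* *If $\alpha>1-\beta/2$, every randomized algorithm needs $n^{1+\Omega(1)}$ oracle calls, whatever its time and memory.*

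The guarantee of SGD has linear cost only for $\alpha\le1/2$. Section 3 explains the mechanism, and Section 4 treats nonconvex sums.

Several ingredients come from sampling and statistical physics. Velocity jumps at a velocity-dependent rate are the basis of the bouncy particle sampler (Bouchard-Côté et al. 2018). Bierkens et al. (2019) combine such jumps with subsampling and control variates. Monmarché et al. (2020) construct exact samplers with small jumps, and theirs is the closest precedent for our update. Chen et al. (2014) use friction to offset gradient noise. Comparing a process with a time-reversed one follows Crooks (1999) and Seifert (2005). In optimization, Even et al. (2021) take momentum steps at Poisson times, and Wang et al. (2026) average along Hamiltonian trajectories. Our analysis uses no mixing estimate, and all proofs are in the appendices.

## 2 Nonsmooth Convex SVRG

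**Assumption 1.** Each $f_i:\mathbb R^d\to\mathbb R$ is convex. The oracle returns a fixed Borel selection $g_i(x)\in\partial f_i(x)$. For some $L,G>0$,
$$\|g_i(x)-g_i(y)\|\le L\|x-y\|+G\qquad\text{for all } i,x,y.$$

**Assumption 2.** $F$ is $\mu$-strongly convex, with $0<\mu\le L$ and minimizer $x^*$.

Assumption 1 holds with $G=2M$ if each $f_i$ is the sum of an $L$-smooth and an $M$-Lipschitz convex function. The algorithm does not need this decomposition. We count real arithmetic, with elementary functions and standard random variables at unit cost.

Write $g=\frac1n\sum_ig_i$ and $\kappa=L/\mu$. We measure progress by
$$V(x)=\langle g(x),x-x^*\rangle,\qquad\text{which satisfies}\qquad F(x)-F(x^*)\le V(x)\le\|g(x)\|^2/\mu .$$

The method has two free parameters, an expected epoch length $m$ and a rate $\rho$. They determine
$$\omega=\sqrt\mu,\qquad\tau=\frac1{\rho\omega},\qquad\delta=\frac\tau m,\qquad\lambda=\frac{4\ln m}{\rho^2},\qquad\theta=\frac{128\lambda G^2\delta^2}{\rho^2}=\frac{512\,G^2\ln m}{\mu\rho^6m^2}.\tag{2.1}$$
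We also use a function $\sigma$ that softly clips its argument to $[-\rho^2,\rho]$:
$$\sigma(s)=s-q_+(s)+q_-(s),\qquad q_+(s)=\frac{\ln(1+e^{\lambda(s-\rho)})}\lambda,\qquad q_-(s)=\frac{\ln(1+e^{-\lambda(s+\rho^2)})}\lambda.\tag{2.2}$$

Within an epoch with snapshot $y$, the state is a position $x$ and a velocity $v$. A **flight** of duration $t$ solves $\dot x=v$, $\dot v=-g(y)-\omega v$ exactly. With $c=g(y)/\omega$, it is the map
$$(x,v)\mapsto\Big(x+\frac{1-e^{-\omega t}}\omega(v+c)-tc,\ \ e^{-\omega t}(v+c)-c\Big).$$

> **Algorithm 1: Kinetic SVRG$(F,x^0,m,\rho,K)$**
>
> For $k=0,\dots,K-1$:
>
> 1. Set $y\leftarrow x^k$ and compute $g(y)$.
> 2. Independently draw $x\sim N(y,\frac{\theta}{\mu m^2}I)$, $v\sim N(0,\frac\theta{m^2}I)$ and $U\sim\mathrm{Unif}[0,\tau]$.
> 3. Fly until time $U$. On the way, at each arrival of a Poisson process of rate $2/\delta$:
>    * Pick $i\in\{1,\dots,n\}$ uniformly and set $u\leftarrow g_i(x)-g_i(y)$.
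>    * With probability $\frac12\big(1+\sigma(\delta\langle u,v\rangle/\theta)\big)$, apply the **kick** $v\leftarrow v-\delta\xi u$, where $\xi\sim\mathrm{Exp}(1)$.
> 4. Set $x^{k+1}\leftarrow x$.
>
> **Output:** $x^K$.

An epoch uses $n+2m$ evaluations in expectation, with $O(d)$ operations for each. The algorithm stores $O(1)$ vectors. If $\sigma$ were zero, it would be a heavy ball method driven by the SVRG estimator. The function $\sigma$ makes a kick slightly more likely when it opposes the current velocity.

**Theorem 1 (Convergence of Kinetic SVRG).** *Let Assumptions 1 and 2 hold, and let $0<\rho\le1/25$ and $m\ge17\kappa/\rho^2$. Then*
$$\mathbb E\big[V(x^{k+1})\mid x^k\big]\le6\rho\,V(x^k)+\frac{768\,G^2d\ln^2m}{\mu\rho^6m^2}.\tag{2.3}$$

For constant $\rho$, the last term has order $G^2d/(\mu m^2)$ up to logarithms. The corresponding error after $m$ steps of SGD is $G^2/(\mu m)$. The condition on $m$ permits a rate of order $\sqrt{\kappa/m}$, as for smooth SVRG in Hannah et al. (2018). Following their idea of taking epochs of length about $n$ gives the next result.

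**Corollary 2.** *Let Assumptions 1 and 2 hold. Let $V_0\ge V(x^0)$ and $0<\epsilon\le V_0$. Define the **effective condition number***
$$\kappa_\epsilon=\kappa+S\ln(2+S),\qquad S=G\sqrt{\frac d{\mu\epsilon}}.$$
*Take $m_0=C_0\kappa_\epsilon$ for a large universal constant $C_0$, and set $m=n+m_0$ and $\rho=\frac1{25}(m_0/m)^{1/4}$. Then Algorithm 1 attains $\mathbb E[F(x^K)-F(x^*)]\le\epsilon$ with*
$$O\Big((n+\kappa_\epsilon)\Big(1+\frac{\ln(V_0/\epsilon)}{1+(\ln(n/\kappa_\epsilon))_+}\Big)\Big)\tag{2.4}$$
*evaluations in expectation, $O(d)$ operations per evaluation, and $O(d)$ memory.*

For smooth components $G$ can be taken arbitrarily small, and (2.4) becomes (1.2).

Strong convexity can be dropped. In the **Lipschitz model**, the $f_i$ are convex on $\mathbb B=\{x:\|x\|\le R\}$. An oracle call at $x\in\mathbb B$ returns $f_i(x)$ and a fixed Borel subgradient selection $g_i(x)$ with $\|g_i(x)\|\le M$.

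**Corollary 3.** *In the Lipschitz model, let $0<\epsilon\le MR$. One can find $\hat x\in\mathbb B$ with $\mathbb EF(\hat x)-\min_{\mathbb B}F\le\epsilon$ at the cost (2.4), where*
$$\kappa_\epsilon=O\Big(\frac{\sqrt dMR}\epsilon\ln\frac{2dMR}\epsilon\Big)$$
*and $\ln(V_0/\epsilon)$ is replaced by $\ln(2MR/\epsilon)$. In particular, $\tilde O(n+\sqrt dMR/\epsilon)$ calls, $\tilde O(nd+d^{3/2}MR/\epsilon)$ operations and $O(d)$ memory suffice.*

Theorem 1 is proved in Appendix A, and Corollaries 2 and 3 in Appendix B. We have not optimized the constants, which are large.

**Remark 1.** Theorem 1 does not involve $n$, and the algorithm remembers nothing about individual components. Take $\rho=1/25$ and $m=m_0$. Then the Lipschitz problem is solved with $O(\ln(2MR/\epsilon))$ full subgradients and $\tilde O(\sqrt dMR/\epsilon)$ sampled ones, however large $n$ is. Mahdavi et al. (2013) obtained a $1/\epsilon$ rate with logarithmically many full gradients for smooth components.

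### 2.1 Optimality

By Corollary 3, nearly linear time buys accuracy $MR\sqrt d/n$. The next theorem shows that unlimited time and memory would buy essentially no more from the same number of calls. Its proof, in Appendix C, adapts the chain construction of Woodworth and Srebro (2016) by hiding each link in a random component.

**Theorem 2 (Lower complexity bound).** *There are universal constants $c,C>0$ with the following property. Let $n\ge2$ and $p\ge1$ be integers, with $Cp^3\ln n\le d\le n$. For every randomized algorithm that makes at most $pn$ calls in the Lipschitz model, there is an instance on which its output $\hat x\in\mathbb B$ satisfies*
$$F(\hat x)-\min_{\mathbb B}F\ge\frac{c}{p^3\sqrt{\ln n}}\cdot\frac{MR\sqrt d}n$$
*with probability at least $5/8$.*

This locates the threshold for nearly linear cost. It does not show that $\sqrt d/\epsilon$ is optimal far below that threshold. Indeed, cutting plane methods are better for very small $\epsilon$.

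## 3 Why is smoothness unnecessary?

This section is informal. We treat $\rho$ as a constant and ignore logarithms.

Consider the energy $H=\frac12\|v\|^2+F(x)-F(x^*)$, first with $\sigma=0$. The kicks then reproduce the force $-g(x)$ on average, but each one also adds energy of order $\delta^2\|u\|^2$. Without smoothness, $\|u\|$ can stay near $G$ however close we are to $x^*$. An epoch therefore adds energy $m\delta^2G^2\approx G^2/(\mu m)$, which is the error of SGD.

Now take $\sigma(s)=s$. Put $s=\delta\langle u,v\rangle/\theta$ and $b=\delta^2\|u\|^2/\theta$. The rate at which a component adds energy becomes proportional to
$$b+sb-s^2.$$
The term $-s^2$ is a friction that acts only along $u$, the direction in which the noise enters. If $v\sim N(0,\theta I)$, the expression has mean zero.

The actual velocity need not be Gaussian. However, the exponential kick sizes and the linear acceptance rule yield an exact inequality: the total energy added is at most $\theta$ times the entropy gained. With the damping accounted for, only about $d$ units of entropy are available. Since $\theta$ is about the energy of one kick, $m$ kicks add only as much energy as $d$ kicks would. The error falls by the factor $d/m$.

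The price is a bias, because component $i$ now has weight $1+\sigma_i$ rather than $1$. The snapshot makes this harmless. The bias enters only through $\sigma_i\langle g_i(x)-g_i(y),x-x^*\rangle$, and this inner product is a combination of three Bregman divergences. Two of them are bounded on average by $V(x)$ and $V(y)$. They shrink as the method converges, even though the subgradient differences do not. The third has time derivative proportional to $s$, so its contribution integrates to a square of the favorable sign. The asymmetric clipping in (2.2) keeps the error in this last step small.

## 4 Nonconvex Kinetic SVRG

Suppose now that each $f_i+\frac\ell2\|\cdot\|^2$ is convex on $\mathbb R^d$, with a subgradient selection $g_i(x)+\ell x$ such that $\|g_i(x)\|\le M$. The sum $F$ may be both nonconvex and nonsmooth. The usual stationarity measure is the gradient of the Moreau envelope,
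$$\mathcal G(z)=2\ell(z-\hat z),\qquad\hat z=\arg\min_x\big\{F(x)+\ell\|x-z\|^2\big\}.$$
SGD attains $\mathbb E\|\mathcal G\|^2\le\epsilon^2$ in $O(\ell\Delta M^2/\epsilon^4)$ steps, where $\Delta\ge F(x^0)-\inf F$ (Davis and Drusvyatskiy 2019). Using Algorithm 1 inside a proximal point loop, as in Davis and Grimmer (2019), improves the exponent.

**Theorem 3.** *In this setting, let $0<\epsilon\le M$. One can find $z$ with $\mathbb E\|\mathcal G(z)\|^2\le\epsilon^2$ using*
$$\tilde O\Big(\Big(1+\frac{\ell\Delta}{\epsilon^2}\Big)\Big(n+\frac{M\sqrt d}\epsilon\Big)\Big)$$
*evaluations in expectation, $O(d)$ operations per evaluation, and $O(d)$ memory.*

The proof is in Appendix D. We have no matching lower bound in this setting.

## Appendix A: Convergence of Kinetic SVRG

### A.1 Preliminaries

Fix the snapshot $y=x^k$. Let $\zeta_t=(x_t,v_t)$ be the process of step 3, continued over all of $[0,\tau]$. Since $U$ is uniform and independent of it, the quantity to be bounded is
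$$V^+:=\mathbb EV(x^{k+1})=\frac1\tau\,\mathbb E\int_0^\tau V(x_t)\,dt.$$
The hypotheses give $m\ge17\cdot25^2$, so $\ln m>9.2$.

Write $\operatorname{avg}_i$ for $\frac1n\sum_i$. At a state $(x,v)$, define
$$u_i=g_i(x)-g_i(y),\qquad s_i=\frac{\delta\langle u_i,v\rangle}\theta,\qquad b_i=\frac{\delta^2\|u_i\|^2}\theta,\qquad\sigma_i=\sigma(s_i).$$
Kicks of type $i$ occur at rate $(1+\sigma_i)/(n\delta)$. A kick of size $\xi$ leaves $x$, $u_i$ and $b_i$ unchanged, and replaces $s_i$ by $s_i-b_i\xi$.

Two facts justify the calculus below.

* Along a flight, $\frac d{dt}f_i(x_t)=\langle g_i(x_t),v_t\rangle$ for almost every $t$. Indeed, $f_i(x_t)$ is locally Lipschitz in $t$. Wherever it is differentiable, the subgradient inequality on both sides of $t$ gives the equality.
* Let $Y_t=1+\|x_t-y\|+\|v_t\|$. For some finite $C$, a kick multiplies $Y_t$ by at most $1+C\xi$, and a flight of duration $t$ multiplies it by at most $e^{Ct}$. The kicks are a subset of the points of a Poisson process with exponential marks. Hence $\sup_{t\le\tau}Y_t$ has all moments. All expectations below are therefore finite, and sums over kicks may be replaced by their compensators.

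Let $D_i(x',x)=f_i(x')-f_i(x)-\langle g_i(x),x'-x\rangle\ge0$, and put
$$h_i(x)=D_i(x,y),\qquad B_i(x)=D_i(x^*,x),\qquad B=\operatorname{avg}_iB_i,\qquad P=F-F(x^*).$$
Expanding the definitions gives
$$V=P+B,\qquad\langle u_i,x-x^*\rangle=h_i(x)+B_i(x)-B_i(y).\tag{A.1}$$
The energy is $H_t=\frac12\|v_t\|^2+P(x_t)$.

**Lemma 1.** *If $\|u_i\|>4G$, then $\|u_i\|^2\le16L(B_i(x)+B_i(y))$. Moreover,*
$$\mathbb E\operatorname{avg}_ih_i(x_0)\le\theta d/2,\qquad\mathbb EH_0\le P(y)+\theta d.$$

*Proof.* Integrating Assumption 1 along a segment gives
$$D_i(x',x)\le\tfrac L2\|x'-x\|^2+G\|x'-x\|.\tag{A.2}$$
Let $w=g_i(x^*)-g_i(x)$ and suppose $w\ne0$. For $r\ge0$ and $z=x^*-rw/\|w\|$,
$$0\le D_i(z,x)=B_i(x)-r\|w\|+D_i(z,x^*)\le B_i(x)-r(\|w\|-G)+\tfrac L2r^2.$$
Optimizing over $r$ gives $\|w\|\le G+\sqrt{2LB_i(x)}$. The same bound holds with $y$ in place of $x$. So if $\|u_i\|>4G$, then
$$\|u_i\|/2\le\|u_i\|-2G\le\sqrt{2LB_i(x)}+\sqrt{2LB_i(y)}.$$
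Squaring proves the first claim.

By (2.1), $G/(\omega m)\le\sqrt\theta/4$. Hence (A.2) gives
$$\mathbb Eh_i(x_0)\le\frac{\kappa\theta d}{2m^2}+\frac{G\sqrt{\theta d}}{\omega m}\le\frac{\theta d}2.$$
Finally, $\mathbb EP(x_0)=P(y)+\mathbb E\operatorname{avg}_ih_i(x_0)$ because $\mathbb Ex_0=y$, and $\frac12\mathbb E\|v_0\|^2\le\theta d/2$. ∎

### A.2 The energy balance

For a function $\phi:\mathbb R\to\mathbb R$, define
$$\mathcal A\phi(s,b)=\phi(s)-(1+\sigma(s))\int_0^\infty e^{-r}\phi(s-br)\,dr.$$
During a flight,
$$\dot H=\langle g(x)-g(y),v\rangle-\omega\|v\|^2=\frac\theta\delta\operatorname{avg}_is_i-\omega\|v\|^2.$$
A kick of type $i$ changes $H$ by $\theta(-\xi s_i+\xi^2b_i/2)$, which has mean $-\theta(s_i-b_i)$. The total drift of $H$ is therefore
$$\frac\theta\delta\operatorname{avg}_i\big[s_i-(1+\sigma_i)(s_i-b_i)\big]-\omega\|v\|^2.$$
The bracket is $\mathcal A$ applied to the identity function. That function equals $\sigma+q$, where $q=q_+-q_-$. Thus
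$$\mathbb EH_\tau+\omega\,\mathbb E\int_0^\tau\|v_t\|^2dt=\mathbb EH_0+\frac\theta\delta\,\mathbb E\int_0^\tau\operatorname{avg}_i\big[\mathcal A\sigma(s_i,b_i)+\mathcal Aq(s_i,b_i)\big]dt.\tag{A.3}$$
We bound $\mathcal Aq$ pointwise, and $\mathcal A\sigma$ by time reversal.

**Lemma 2 (Clipping).** *We have $-\rho^2\le\sigma\le\rho$. At every state,*
$$\mathcal Aq(s_i,b_i)\le-\frac\rho4q_+(s_i)+\frac1m+(1+\rho)\,b_i\,\mathbf 1\{\|u_i\|>4G\}.$$

*Proof.* Let $\chi(t)=e^t/(1+e^t)$. Then
$$q'(s)=\chi(\lambda(s-\rho))+\chi(-\lambda(s+\rho^2)).$$
The two arguments have negative sum, so $0\le q'\le1$. Hence $\sigma$ is nondecreasing, and its limits at $-\infty$ and $+\infty$ are $-\rho^2$ and $\rho$. Also $\chi(t)\le\ln(1+e^t)$, and $\ln\chi$ is 1-Lipschitz. Therefore
$$q'(s-t)\le e^{\lambda t}q'(s)\le\lambda e^{\lambda t}\big(q_+(s)+q_-(s)\big)\qquad(t\ge0).\tag{A.4}$$
Integration by parts gives
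$$\mathcal Aq(s,b)=-\sigma(s)q(s)+(1+\sigma(s))\,b\int_0^\infty e^{-r}q'(s-br)\,dr.\tag{A.5}$$

We first bound $\sigma q$ from below, using $1/\lambda\le\rho^2/4$. If $s\ge3\rho/4$, then
$$\sigma(s)\ge\sigma(3\rho/4)\ge3\rho/4-1/\lambda\ge\rho/2.$$
Otherwise $q_+(s)\le e^{-\lambda\rho/4}/\lambda\le1/(2m)$. Since $|\sigma-\rho/2|\le1$, both cases give $\sigma q_+\ge\frac\rho2q_+-\frac1{2m}$.

In the same way, $\sigma(s)\le-\rho^2/2$ for $s\le-3\rho^2/4$, and otherwise $q_-(s)\le e^{-\lambda\rho^2/4}/\lambda\le1/(2m)$. Hence $-\sigma q_-\ge\frac{\rho^2}2q_--\frac1{2m}$. Adding the two bounds,
$$-\sigma q\le-\frac\rho2q_+-\frac{\rho^2}2q_-+\frac1m.\tag{A.6}$$

If $\|u_i\|\le4G$, then $\lambda b_i\le\rho^2/8$ by (2.1). By (A.4), the last term of (A.5) is then at most
$$\frac{(1+\rho)\lambda b_i}{1-\lambda b_i}(q_++q_-)\le\frac{\rho^2}4(q_++q_-).$$
If $\|u_i\|>4G$, that term is at most $(1+\rho)b_i$, since $q'\le1$. Combining either bound with (A.6) proves the lemma. ∎

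**Lemma 3 (Time reversal).**
$$\frac\theta\delta\,\mathbb E\int_0^\tau\operatorname{avg}_i\mathcal A\sigma(s_i,b_i)\,dt\le\frac12\mathbb EH_\tau+\theta d\Big(\frac1\rho+\ln(2m^2)-1\Big).$$

*Proof.* A path is determined by $\zeta_0$ and its finite list of kicks $(t_j,i_j,\xi_j)$, with $0<t_1<t_2<\dots<\tau$. As reference measure we take Lebesgue measure in $\zeta_0$, the $t_j$ and the $\xi_j$, and counting measure in the number and types of kicks. Let $s^j,b^j$ be the values of $s_{i_j},b_{i_j}$ just before kick $j$. Let $\varphi_0$ be the density of $\zeta_0$. The path has density
$$\pi=\varphi_0(\zeta_0)\exp\Big(-\frac1\delta\int_0^\tau(1+\operatorname{avg}_i\sigma_i)\,dt\Big)\prod_j\frac{1+\sigma(s^j)}{n\delta}\,e^{-\xi_j}.$$

We define a second law on paths by running backward from time $\tau$. Draw $\zeta_\tau$ from the density $\varphi_1$ of $N(x^*,\frac{2\theta}\mu I)\otimes N(0,2\theta I)$, and follow the flight equation backward. At the points of a Poisson process of rate $1/\delta$, choose $i$ uniformly and undo a kick, $v\leftarrow v+\delta\xi u_i$. Here $\xi\ge0$ has density
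$$\big(1+\sigma(s'+b_i\xi)\big)\exp\Big(-\int_0^\xi\big(1+\sigma(s'+b_ir)\big)dr\Big),$$
where $s'$ is the value of $s_i$ just before the kick is undone. This is a probability density, because $1+\sigma\ge1-\rho^2>0$.

For a fixed list of kicks, the map $\zeta_0\mapsto\zeta_\tau$ is a Borel bijection. Each kick translates $v$ by a function of $x$, so it preserves Lebesgue measure by Fubini's theorem. The flights are affine, and their determinants multiply to $e^{-\omega d\tau}=e^{-d/\rho}$. At kick $j$ we have $s'=s^j-b^j\xi_j$. So with respect to the same reference measure, the backward law has density
$$\tilde\pi=\varphi_1(\zeta_\tau)\,e^{-d/\rho}\,e^{-\tau/\delta}\prod_j\frac{1+\sigma(s^j)}{n\delta}\exp\Big(-\xi_j-\int_0^{\xi_j}\sigma(s^j-b^jr)\,dr\Big).$$

Jensen's inequality gives $\mathbb E\ln(\tilde\pi/\pi)\le0$ under the forward law. Written out, this is
$$\mathbb E\Big[\frac1\delta\int_0^\tau\operatorname{avg}_i\sigma_i\,dt-\sum_j\int_0^{\xi_j}\sigma(s^j-b^jr)\,dr\Big]\le\frac d\rho+\mathbb E\ln\frac{\varphi_0(\zeta_0)}{\varphi_1(\zeta_\tau)}.\tag{A.7}$$
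For $\xi\sim\mathrm{Exp}(1)$,
$$\mathbb E\int_0^\xi\sigma(s-br)\,dr=\int_0^\infty e^{-r}\sigma(s-br)\,dr.$$
Replacing the sum by its compensator therefore turns the left side of (A.7) into $\frac1\delta\mathbb E\int_0^\tau\operatorname{avg}_i\mathcal A\sigma(s_i,b_i)\,dt$. On the right side, the two Gaussian densities give
$$\mathbb E\ln\frac{\varphi_0(\zeta_0)}{\varphi_1(\zeta_\tau)}=d\ln(2m^2)-d+\frac{\mathbb E\big[\|v_\tau\|^2+\mu\|x_\tau-x^*\|^2\big]}{4\theta}.$$
By strong convexity, the last term is at most $\mathbb EH_\tau/(2\theta)$. Multiplying by $\theta$ completes the proof. ∎

Define
$$e_i(t)=\frac\theta\delta\int_0^tq_+(s_i)\,dt',\qquad E=\mathbb E\operatorname{avg}_ie_i(\tau),\qquad Z=\theta d\Big(\frac1\rho+3\ln m\Big).$$

**Lemma 4 (Energy bound).**
$$\frac12\mathbb EH_\tau+\omega\,\mathbb E\int_0^\tau\|v_t\|^2dt+\frac\rho4E\le V(y)+V^++Z.$$

*Proof.* Substitute Lemmas 2 and 3 into (A.3). The term $1/m$ contributes $\theta\tau/(\delta m)=\theta$. By Lemma 1 and $16(1+\rho)\le17$, the indicator term contributes at most
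$$17\delta L\,\mathbb E\int_0^\tau\big(B(x_t)+B(y)\big)dt\le\frac{17\kappa}{\rho^2m}\big(V^++B(y)\big)\le V^++B(y).$$
Lemma 1 also gives $\mathbb EH_0\le P(y)+\theta d$, and $P(y)+B(y)=V(y)$. The remaining terms sum to $\theta+\theta d(1/\rho+\ln(2m^2))$, which is at most $Z$. ∎

### A.3 The bias

**Lemma 5.** *For every $i$, almost surely,*
$$-\int_0^\tau\sigma_i\,h_i(x_t)\,dt\le\rho^2\tau\big(h_i(x_0)+e_i(\tau)\big).$$

*Proof.* The function $h(t)=h_i(x_t)$ is nonnegative and absolutely continuous. Almost everywhere,
$$\dot h=\langle u_i,v\rangle=\frac\theta\delta s_i\le\frac\theta\delta\sigma_i+\dot e_i.$$
Let $a(t)=(h(t)-h(0)-e_i(t))_+$. Then $a(0)=0$, and $a\dot a\le\frac\theta\delta\sigma_ia$ almost everywhere. Hence
$$\int_0^\tau\sigma_ia\,dt\ge\frac\delta{2\theta}a(\tau)^2\ge0.$$
The remainder $h-a=\min\{h,\,h(0)+e_i\}$ lies in $[0,\,h(0)+e_i(\tau)]$. Since $\sigma_i\ge-\rho^2$, the claim follows. ∎

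### A.4 Proof of Theorem 1

Let
$$W_t=\langle v_t,x_t-x^*\rangle+\frac\omega2\|x_t-x^*\|^2.$$
Completing the square gives $W_\tau\ge-\|v_\tau\|^2/(2\omega)\ge-H_\tau/\omega$. Since $v_0$ is centered and independent of $x_0$, strong convexity gives $\mathbb EW_0\le\mathbb EH_0/\omega$.

Adding the contributions of flights and kicks, the drift of $W$ is
$$\|v\|^2-V(x)-\operatorname{avg}_i\sigma_i\langle u_i,x-x^*\rangle.$$
By (A.1) and $-\rho^2\le\sigma_i\le\rho$, this is at most
$$\|v\|^2-(1-\rho^2)V(x)+\rho B(y)-\operatorname{avg}_i\sigma_ih_i(x).$$
Integrate over $[0,\tau]$, take expectations, apply Lemma 5, and multiply by $1/\tau=\rho\omega$. We obtain
$$(1-\rho^2)V^+\le\rho\Big[\mathbb EH_\tau+\omega\,\mathbb E\int_0^\tau\|v_t\|^2dt+\rho E\Big]+\rho\Big[\mathbb EH_0+B(y)+\rho\,\mathbb E\operatorname{avg}_ih_i(x_0)\Big].$$
The first bracket is at most $4(V(y)+V^++Z)$ by Lemma 4. The second is at most $V(y)+2\theta d\le V(y)+Z$ by Lemma 1. Therefore
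$$(1-4\rho-\rho^2)V^+\le5\rho\,(V(y)+Z).$$
For $\rho\le1/25$, the coefficient on the left is at least $5/6$. So $V^+\le6\rho V(y)+6\rho Z$. Finally, $\ln m>9.2$ gives
$$6\rho Z=6\theta d(1+3\rho\ln m)\le\tfrac32\theta d\ln m=\frac{768\,G^2d\ln^2m}{\mu\rho^6m^2}.\qquad∎$$

## Appendix B: Upper Complexity Bounds

**Proof of Corollary 2.** We have $\rho\le1/25$. For large $C_0$ we also have $\rho^2m\ge m_0/625\ge17\kappa$, so Theorem 1 applies.

The function $t^{1/4}/\ln t$ increases for $t\ge e^4$. Hence
$$\frac{\rho^3m}{\ln m}=\frac{m_0^{3/4}}{25^3}\cdot\frac{m^{1/4}}{\ln m}\ge\frac1{25^3}\cdot\frac{m_0}{\ln m_0}\ge56S.$$
The last step holds for a large universal $C_0$, because $m_0\ge C_0\max\{1,S\ln(2+S)\}$. So the additive term in (2.3) is at most $768\epsilon/56^2\le\epsilon/4$.

Since $6\rho\le1/4$, iterating (2.3) gives $\mathbb EV(x^K)\le(6\rho)^KV_0+\epsilon/3$. It suffices to take
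$$K=\Big\lceil\frac{\ln(2V_0/\epsilon)}{\ln(1/(6\rho))}\Big\rceil.$$
The denominator satisfies
$$\ln\frac1{6\rho}\ge\ln4+\frac14\ln\Big(1+\frac n{m_0}\Big)=\Omega\big(1+(\ln(n/\kappa_\epsilon))_+\big).$$
Each epoch costs $n+2m=O(n+\kappa_\epsilon)$ evaluations in expectation, which gives (2.4). ∎

**Proof of Corollary 3.** We first extend each component to $\mathbb R^d$, dropping the index $i$. Let $t(x)=\max\{1,\|x\|/R\}$. For $z\in\mathbb B$, let
$$r(z)=f(0)-f(z)+\langle g(z),z\rangle\in[0,2MR].$$
Define
$$\tilde f(x)=\sup_{z\in\mathbb B}\big\{f(z)+\langle g(z),x-z\rangle+(2MR-r(z))(t(x)-1)\big\}.$$
Each function in braces is convex and $3M$-Lipschitz in $x$. With $t=t(x)$ and $\bar x=x/t\in\mathbb B$, it equals
$$f(0)+t\big[f(z)+\langle g(z),\bar x-z\rangle-f(0)\big]+2MR(t-1).$$
So the supremum is attained at $z=\bar x$, and
$$\tilde f(x)=f(\bar x)+(t-1)\big(f(\bar x)-f(0)+2MR\big)\ge f(\bar x),$$
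with equality on $\mathbb B$. A subgradient of $\tilde f$ of norm at most $3M$ is
$$g(\bar x)+(2MR-r(\bar x))\frac{x}{R\|x\|}\mathbf 1\{\|x\|>R\}.$$
It is computed from two oracle calls, at $\bar x$ and at $0$.

Apply Corollary 2 to the components $\tilde f_i+\frac\mu2\|\cdot\|^2$, with
$$\mu=L=\epsilon/R^2,\qquad G=6M,\qquad x^0=0,\qquad V_0=M^2/\mu,$$
and accuracy $\epsilon/2$. Then $S=6\sqrt{2d}\,MR/\epsilon$. The regularizer is nonnegative, and is at most $\epsilon/2$ on $\mathbb B$. Hence $\hat x=x^K/t(x^K)$ has expected suboptimality at most $\epsilon$. ∎

**Proof of Corollary 1.** If $\alpha+\beta/2<1$, then in Corollary 3 we have $\kappa_\epsilon=O(n^{\alpha+\beta/2}\ln n)$ and $\ln(2MR/\epsilon)=O(\ln n)$. So (2.4) is $O(n)$.

If $\alpha+\beta/2>1$, apply Theorem 2 with $p=\lfloor n^\nu\rfloor$, where $0<3\nu<\min\{\beta,\ \alpha+\beta/2-1\}$. For large $n$, the error in Theorem 2 exceeds $2\epsilon$. An algorithm with expected cost at most $pn/8$ stops within $pn$ calls with probability at least $7/8$. On some instance its error therefore exceeds $2\epsilon$ with probability at least $1/2$, so its expected error exceeds $\epsilon$. ∎

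## Appendix C: Lower Complexity Bound

**Proof of Theorem 2.** By scaling, take $M=R=1$. Set
$$T=pn,\quad k=128p,\quad\Lambda=\ln(100pn^2),\quad\gamma=\sqrt{\frac{2\Lambda}d},\quad J=\Big\lfloor\frac d{1152k^3\Lambda}\Big\rfloor,\quad N=\Big\lfloor\frac nJ\Big\rfloor.$$
For large $C$, the hypothesis gives $\Lambda=O(\ln n)$ and $J\ge1$. Also $Jk\le n$ and $N\ge n/(2J)$.

*The instance.* Fix $J$ disjoint groups of $N$ indices each. For $a\le J$ and $j\le k$, independently draw $w_{a,j}$ uniformly from $\{\pm d^{-1/2}\}^d$ and $I_{a,j}$ uniformly from group $a$. Define the links
$$\psi_{a,1}(x)=\big((3k-1)\gamma-\langle w_{a,1},x\rangle\big)_+,\qquad\psi_{a,j}(x)=\big(\langle w_{a,j-1}-w_{a,j},x\rangle-2\gamma\big)_+\quad(j\ge2).$$
Let
$$f_i=\frac1{2k}\sum_{(a,j):\,I_{a,j}=i}\psi_{a,j}.$$
Each $f_i$ is convex and 1-Lipschitz. In the returned subgradient, a link contributes only where it is positive. Telescoping shows that
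$$\langle w_{a,k},x\rangle\le\gamma\quad\Longrightarrow\quad\sum_j\psi_{a,j}(x)\ge k\gamma.\tag{C.1}$$

*A truncated oracle.* Keep a counter $j_a$ for each group, initially $0$. The links $j\le j_a$ and their vectors $w_{a,j}$ are called revealed. When a component $i$ of group $a$ is queried, first increase $j_a$ by one if $j_a<k$ and $I_{a,j_a+1}=i$. Then answer using only the revealed links. We run the algorithm against this oracle.

*Three events.* Let $x^\circ=3k\gamma\sum_{a,j}w_{a,j}$. Then $\mathbb E\|x^\circ\|^2=9k^3\gamma^2J\le1/64$. So the event
$$\mathcal E_1:\quad\|x^\circ\|\le1/2$$
has probability at least $15/16$. On $\mathcal E_1$, each vector $z_{a,j}=x^\circ-3k\gamma w_{a,j}$ has norm at most $1$, because $3k\gamma\le1/8$.

Let $\mathcal E_2$ be the event that $|\langle w_{a,j},z\rangle|\le\gamma$ for all $a,j$ and all of the following points $z$:

* every query made while $w_{a,j}$ is unrevealed, including the query that reveals it;
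* the output, if $w_{a,j}$ is never revealed;
* the point $z_{a,j}$, if its norm is at most $1$.

In each case, the point and the condition for including it do not depend on $w_{a,j}$. By Hoeffding's inequality, each bound fails with probability at most $2e^{-\Lambda}$. So $\mathcal E_2$ fails with probability at most $2(T+2)Jke^{-\Lambda}\le1/16$.

Call link $(a,j)$ lucky if it is revealed within the first $N/16$ queries made to group $a$ while $j_a=j-1$. Condition on all randomness except $I_{a,j}$. Until this link is revealed, the run agrees with the run in which it is never revealed. So it is lucky with probability at most $1/16$. By Markov's inequality, the event
$$\mathcal E_3:\quad\text{at most }Jk/4\text{ links are lucky}$$
has probability at least $3/4$.

All three events hold with probability at least $5/8$. Assume that they do.

*Conclusion.* Consider a query to group $a$, and let $j_a$ be the counter just before it. By $\mathcal E_2$, all links $j\ge j_a+2$ vanish at the query point. Link $j_a+1$ is either absent from the queried component or revealed by this query. So the truncated and true oracles give the same answers throughout the run.

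By $\mathcal E_1$ and $\mathcal E_2$, we have $x^\circ\in\mathbb B$ and $|\langle w_{a,j},x^\circ\rangle-3k\gamma|\le\gamma$ for all $a,j$. Every link vanishes at $x^\circ$, so $\min_{\mathbb B}F=0$.

Each revealed link that is not lucky uses more than $N/16$ queries, and these sets of queries are disjoint. So there are at most $16T/N\le32pJ=Jk/4$ such links. With $\mathcal E_3$, at most $Jk/2$ links are revealed in total. Hence $w_{a,k}$ is unrevealed in at least $J/2$ groups. By $\mathcal E_2$ and (C.1),
$$F(\hat x)\ge\frac1{2kn}\cdot\frac J2\cdot k\gamma=\frac{J\gamma}{4n}=\Omega\Big(\frac{\sqrt d}{p^3n\sqrt{\ln n}}\Big).$$
This holds with probability at least $5/8$ for the random instance, and therefore for some fixed instance. ∎

## Appendix D: Nonconvex Analysis

**Proof of Theorem 3.** Let $T=\max\{1,\lceil16\ell\Delta/\epsilon^2\rceil\}$, $\epsilon'=\epsilon^2/(16\ell)$ and $z_0=x^0$.

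Given $z_t$, the components $f_i+\ell\|\cdot-z_t\|^2$ satisfy Assumptions 1 and 2 with $L=2\ell$, $G=2M$ and $\mu=\ell$. Apply Corollary 2 to them, starting from $z_t$, with $V_0=M^2/\ell$ and accuracy $\epsilon'$. Call the result $z_{t+1}$. Here $S=8M\sqrt d/\epsilon$, so this step costs $\tilde O(n+M\sqrt d/\epsilon)$ evaluations.

By strong convexity of the subproblem,
$$\mathbb E[F(z_{t+1})\mid z_t]\le F(\hat z_t)+\ell\|\hat z_t-z_t\|^2+\epsilon'\le F(z_t)-\frac{\|\mathcal G(z_t)\|^2}{8\ell}+\epsilon'.$$
Summing over $t<T$ gives
$$\frac1T\sum_{t<T}\mathbb E\|\mathcal G(z_t)\|^2\le8\ell\Big(\frac\Delta T+\epsilon'\Big)\le\epsilon^2.$$
Output $z_t$ for an index $t<T$ drawn uniformly in advance. ∎
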